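\documentclass[reqno]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{rmk}[dfn]{Remark}
\newtheorem{cnstr}[dfn]{Construction}
\newtheorem{cnv}[dfn]{Convention}
\newtheorem{exm}[dfn]{Example}
\newtheorem{rec}[dfn]{Recollection}
\newtheorem{qst}{Open Question}
\theoremstyle{plain}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{cor}[dfn]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sbb}{\mathbb{S}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\BPn}[1]{\BP\langle #1\rangle}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Hom}{\mathrm{Hom}}
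\newcommand{\Kos}{\mathrm{Kos}}
\newcommand{\sKos}{\widetilde{\mathrm{Kos}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}

\title{Wilson Spaces, Bocksteins, and the Telescope Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We identify a complete obstruction to the telescope conjecture. At every prime $p$ and height $h$, a $T(h)$-local spectrum is $K(h)$-local if and only if the Bocksteins $\Sigma^\infty\CP^\infty\to\Sigma^\infty\K(\Z/p^k,2)$ are smash nilpotent on its reduction modulo a type $h$ complex, with an exponent independent of $k$.

The evenness of Wilson spaces forces these maps to vanish on the penultimate ring in the telescopic Bockstein tower of Chatham, Hahn, and Yuan. That ring is therefore $K(h)$-local. It follows that the Bousfield classes in the tower are not all distinct at any height $h\ge 2$, which answers a question of those authors.
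\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

At a prime $p$ and a height $h\ge1$, there are two ways to isolate $v_h$-periodic information. Localization at a telescope $T(h)$ records the periodic families in the homotopy of finite complexes. Localization at Morava $K$-theory $K(h)$ is governed by formal groups, and is far more computable. Every $K(h)$-local spectrum is $T(h)$-local, and Ravenel's telescope conjecture \cite{Rav84} asserted the converse. Mahowald and Miller proved it for $h=1$ \cite{Mah,Mil}. Burklund, Hahn, Levy, and Schlank disproved it for all $h\ge2$ \cite{BHLS}.

This leaves the problem of saying what the difference between the two localizations consists of. The counterexamples of \cite{BHLS} violate a necessary condition for being $K(h)$-local, namely descent along the infinite cyclotomic extension. We give a condition that is both necessary and sufficient. It involves only one family of maps of Eilenberg--MacLane spaces.

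\begin{cnstr}
For $k\ge1$, write $\K_k=\K(\Z/p^k,2)$. Reduction of the first Chern class modulo $p^k$ defines a map
\[\rho_k\colon \Sigma^\infty\CP^\infty\longrightarrow\Sigma^\infty \K_k.\]
Under the $p$-adic equivalence $\K(\mathbb{Q}_p/\Z_p,1)\to\CP^\infty$ this is a Bockstein, and we will call it one.
\end{cnstr}

\begin{thm}\label{thm:main}
Let $p$ be any prime, let $h\ge1$, and let $V$ be a finite $p$-local spectrum of type $h$. For a $T(h)$-local spectrum $M$, the following are equivalent:
\begin{enumerate}
\item $M$ is $K(h)$-local.
\item There is an integer $c\ge 1$ such that $\rho_k^{\otimes c}\otimes V\otimes M$ is null for every $k$.
\end{enumerate}
\end{thm}

The implication from (1) to (2) is easy. The content is the converse, which says that the telescope conjecture can fail in no other way.

\begin{exm}
If $h=1$, then $\Sigma^\infty\K_k$ is $T(1)$-acyclic \cite{CSYAmbi}, and we recover the theorem of Mahowald and Miller. If $h\ge2$, then Theorem \ref{thm:main} and \cite{BHLS} show that for each $c$ some $T(h)\otimes\rho_k^{\otimes c}$ is essential, even though $K(h)\otimes\rho_k$ is null.
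\end{exm}

\subsection{The telescopic Bockstein tower}
Let $\nu(i)=(p^{i+1}-1)/(p-1)$, and let $W_i=\Omega^\infty\Sigma^{2\nu(i)}\BPn{i}$ be the corresponding Wilson space. Chatham, Hahn, and Yuan \cite{CHY} invert the bottom cell of $\Sigma^\infty_+W_{h-1}$ to obtain an even $\E_\infty$-ring $R_{h-1}$ of height $h$. They reach its top chromatic layer through the Bocksteins
\[\Sigma^h\mathrm{H}\F_p\to\Sigma^{h+1}\mathrm{H}\Z\to\cdots\to\Sigma^{2\nu(h-2)+1}\BPn{h-2}\to\Sigma^{2\nu(h-1)}\BPn{h-1}.\]

\begin{dfn}
For $0\le i\le h-1$, let
\[B_h(i)=L_{T(h)}\Sigma^\infty_+\Omega^\infty\Sigma^{2\nu(i)+h-i-1}\BPn{i}\,[z^{-1}].\]
Inverting $z$ means passing to the factor on which the higher root of unity given by $\Sigma^h\mathrm{H}\F_p$ is primitive, in the sense of \cite{CSYCyc}.
\end{dfn}

These rings form a tower $B_h(0)\to\cdots\to B_h(h-1)$. Its first term is the infinite cyclotomic extension of the $T(h)$-local sphere, and its last term has $K(h)$-localization $L_{K(h)}R_{h-1}$. Open Question 6 of \cite{CHY} asks whether the terms have distinct Bousfield classes, and whether these classes redshift.

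\begin{thm}\label{thm:tower}
For every prime and every $h\ge2$, the ring $B_h(h-2)$ is $K(h)$-local. In the $T(h)$-local category, $B_h(h-2)$ and $B_h(h-1)$ both have the Bousfield class of $K(h)$.
\end{thm}

The first half of the question therefore has a negative answer. At $h=2$ the theorem says that the infinite cyclotomic extension is $K(2)$-local, a possibility raised in \cite{BCSY}. For the second half of the question, we settle the top of the tower.

\begin{cor}\label{cor:redshift}
For $h\ge1$, the localized algebraic $K$-theory $L_{T(h+1)}K(B_h(h-1))$ has the same $T(h+1)$-local Bousfield class as $B_{h+1}(h-1)$.
\end{cor}

\subsection{The method, and earlier work}
Mahowald, Ravenel, and Shick \cite{MRS} proposed that the failure of the telescope conjecture is carried by polynomial classes $b_{i,j}$ in a localized Adams spectral sequence. At height $1$ these are the classes killed by Miller's differentials. Our main geometric step realizes the $b_{i,j}$ as \emph{coefficients of the Bockstein}. We do this over Ravenel's Thom spectra $X(n)$, for any prescribed number of consecutive values of $i$ at once.

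Suppose that the Bocksteins are uniformly nilpotent. Then passing from $X(p^r)$ to $X(p^{r+m})$ multiplies nilpotence exponents by only $O(m)$, so these exponents grow subexponentially in $r$. On the other hand, the cohomology of the Morava stabilizer group forces them either to stay bounded or to grow exponentially. They are therefore bounded, and this implies the telescope conjecture.

Interpolating between $\Sbb$ and $\MU$ by the $X(n)$ is the method of Devinatz, Hopkins, and Smith \cite{DHS}. The use of the virtual cohomological dimension of the stabilizer group goes back to Hopkins and Ravenel \cite{Orange}.

\begin{rmk}
Ben-Moshe \cite[Theorem 2]{BM} records an unpublished theorem that the colimit of the finite Galois extensions of the $T(h)$-local sphere is Morava $E$-theory. This is the closest positive result that we know of, and we do not use it. Chedalavada \cite{Che} has given a $K$-theoretic proof of the height $1$ conjecture. Our proofs of Theorems \ref{thm:main} and \ref{thm:tower} use no algebraic $K$-theory.
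\end{rmk}

\subsection{A further open question}
We do not determine the Bousfield classes of the $B_h(i)$ for $i<h-2$, or their behavior under $K$-theory.

\begin{qst}
Do $B_h(i)$ and $B_h(i+1)$ have the same Bousfield class exactly when $h-i$ is even? The same parity governs the extension of orientations in \cite[Section 6.3]{CHY}.
\end{qst}

\subsection{Organization}
Section \ref{sec:tower} deduces the results above from a statement about rings, Theorem \ref{thm:ring}, whose proof occupies the rest of the paper. Section \ref{sec:Xn} collects facts about $X(n)$. Section \ref{sec:coeff} realizes the $b_{i,j}$, and Section \ref{sec:Koszul} studies the effect of killing them. Section \ref{sec:gap} contains the input from the stabilizer group. Section \ref{sec:growth} proves the theorem after smashing with $X(n)$ for large $n$, and Section \ref{sec:descent} removes the $X(n)$.

\subsection{Conventions}
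Spectra are $p$-local. We fix $h\ge1$, and put $q=p^h$ and $I_h=(p,v_1,\dots,v_{h-1})$. A map under $\Sbb$ is called \emph{unital}. For a spectrum $Z$ with a unit, $\cI(Z)$ is the fiber of $\Sbb\to Z$. We write $\MU^{(d)}$ for the $d$-skeleton of $\MU$, and $\mathsf{C}$ for the fiber of $\Sbb\to L_h\Sbb$.

The spectra on which the $\rho_k$ are uniformly smash nilpotent form a thick subcategory, so Theorem \ref{thm:main} does not depend on $V$. By \cite[Theorem 1.3]{Bur} we may take $V$ to be an $\E_3$-ring with
\[\BP_*V=\BP_*/J,\qquad J=(p^{i_0},v_1^{i_1},\dots,v_{h-1}^{i_{h-1}}).\]
Fix $v\in\pi_*V$ whose Hurewicz image is a positive power of $v_h$ \cite{HS}, and let $T=V[v^{-1}]$.

We use the Hopkins--Ravenel theorem \cite[Chapter 8]{Orange} in the following form: $L_h$ is smashing, and $\cI(\BP)^{\otimes e}\to L_h\Sbb$ is null for some $e$. Note also that $\MU\otimes T\otimes\mathsf{C}=0$.

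\section{The criterion and the Bockstein tower}\label{sec:tower}

\begin{rec}\label{rec:ambi}
Limits and colimits of $T(h)$-local spectra over a $\pi$-finite space $X$ agree \cite{CSYAmbi}. Hence the global sections functor on local systems of $T$-modules over $X$ preserves colimits. Equivalently, the constant local system $T$ is compact. In particular $T\otimes X_+$ is a perfect $T$-module. The same statements hold if $X$ fibers over a finite complex with $\pi$-finite fibers.
\end{rec}

\begin{dfn}
An $\E_1$-ring $A$ has \emph{Bockstein exponent at most $c$} if, for all $k$ and $m$, the composite
\[(\Sigma^\infty\CP^m)^{\otimes c}\xrightarrow{\ \rho_k^{\otimes c}\ }(\Sigma^\infty\K_k)^{\otimes c}\longrightarrow T\otimes A\otimes(\Sigma^\infty\K_k)^{\otimes c}\]
is null.
\end{dfn}

\begin{thm}\label{thm:ring}
If $A$ has finite Bockstein exponent, then $T\otimes A$ is $L_h$-local.
\end{thm}

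Assume this for the remainder of the section. For $T(h)$-local $M$ we have $T\otimes M\simeq V\otimes M$. If this spectrum is $L_h$-local, then $M\to L_{K(h)}M$ is a $V$-equivalence of $T(h)$-local spectra, so $M$ is $K(h)$-local.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Modulo the nilpotent ideal $I_h$, the leading coefficient of the $p^k$-series of $\BP\otimes T$ is a unit. Therefore $[p^k]\colon\CP^\infty\to\CP^\infty$ is surjective in $\BP\otimes T$-homology. Since $\rho_k\circ[p^k]$ is null and this homology is free, $\BP\otimes T\otimes\rho_k$ is a null map of modules. If $M$ is $K(h)$-local, then $V\otimes M$ is a retract of a spectrum with an $e$-step filtration by $\BP\otimes T$-modules. So (2) holds with $c=e$.

Conversely, assume (2). Put $M'=V\otimes M$ and $A=\Hom(M',M')$. By Recollection \ref{rec:ambi},
\[T\otimes A\otimes(\Sigma^\infty\K_k)^{\otimes c}\simeq\Hom\big(M',\,T\otimes M'\otimes(\Sigma^\infty\K_k)^{\otimes c}\big),\]
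so $A$ has Bockstein exponent at most $c$. The $T\otimes A$-module $T\otimes M'$ is then $L_h$-local, and so is its retract $V\otimes M$.
\end{proof}

\begin{prop}\label{prop:Wilson}
For $h\ge2$, the ring $B=B_h(h-2)$ has Bockstein exponent at most $1$.
\end{prop}

\begin{proof}
Let $\delta\colon\Sigma^h\mathrm{H}\Z/p^k\to\Sigma^{2\nu(h-2)+1}\BPn{h-2}$ be the composite of the integral Bockstein with the maps in the tower. It is a map of $\MU$-modules, and it induces a primitive higher root of unity $\omega\colon\K(\Z/p^k,h)\to\mathrm{GL}_1B$. By \cite[Theorem A]{BCSY}, the cup product and $\omega$ define a Fourier equivalence
\[L_{T(h)}(B\otimes\K_{k+})\simeq B^{\K(\Z/p^k,h-2)}.\]
Under this equivalence, $\rho_k$ corresponds to the composite
\[\CP^\infty\times\K(\Z/p^k,h-2)\xrightarrow{\ x\cup\iota\ }\K(\Z/p^k,h)\xrightarrow{\ \omega\ }\mathrm{GL}_1B.\]
It is enough to show that $\delta(x\cup\iota)=0$. The Chern class $x$ lifts to $\MU^2(\CP^\infty)$, so we need only prove that $\delta(\iota)=0$.

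If $h=2$, then $\delta(\iota)$ lies in $\mathrm{H}^1$ of a discrete space. If $h\ge3$, apply to $\iota$ all of the Bocksteins but the last. The result is a $\BPn{h-3}$-cohomology class of degree $2\nu(h-3)$, that is, a map to $W_{h-3}$. Hence $\delta(\iota)$ is pulled back from a class of odd degree in $\BPn{h-2}^*(W_{h-3})$. That group is zero, because $W_{h-3}$ has even cells \cite{Wilson}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tower}]
By Proposition \ref{prop:Wilson} and Theorem \ref{thm:ring}, the ring $B_h(h-2)$ and its algebra $B_h(h-1)$ are $K(h)$-local. They are nonzero, since $L_{K(h)}R_{h-1}\ne0$ \cite{CHY}. For any nonzero $K(h)$-local spectrum $M$, the spectrum $T\otimes M$ has the Bousfield class of $K(h)$ \cite{HovStr}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:redshift}]
Put $B=B_h(h-1)$. Suspending the tautological map to $\mathrm{gl}_1B$ gives
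\[\Sigma^{2\nu(h-1)+1}\BPn{h-1}\to\mathrm{pic}(B)\to\mathrm{gl}_1L_{T(h+1)}K(B).\]
The resulting higher root of unity is primitive, by cyclotomic redshift \cite{BMCSY}. Thus $L_{T(h+1)}K(B)$ is a $B_{h+1}(h-1)$-algebra, and is $K(h+1)$-local by Theorem \ref{thm:tower}. It is nonzero by \cite{BSY}, so it has the Bousfield class of $K(h+1)$.
\end{proof}

\section{The spectra \texorpdfstring{$X(n)$}{X(n)}}\label{sec:Xn}

\begin{rec}[{\cite{DHS}, \cite[Section 6.5]{Green}}]\label{rec:Xn}
The Thom spectrum $X(n)$ of $\Omega\mathrm{SU}(n)\to\mathrm{BU}$ is an $\E_2$-ring, and $X(1)=\Sbb$. The map $X(n)\to\MU$ is $(2n-1)$-connected, and $X(n)$ has an orientation class on $\CP^n$. As an $X(n)$-module, $X(n+1)$ has one cell in each dimension $2nj$ with $j\ge0$. Suppose that $p^r\le n<p^{r+1}$. Then
\[\BP_*X(n)=\BP_*[t_1,\dots,t_r][x_d: 0<d<n,\ d\ne p^i-1],\]
with the $x_d$ primitive. All $X(n)$ in this range are wedges of suspensions of a single spectrum, so there are unital maps between any two of them.
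\end{rec}

\begin{cnv}
We write $Q=Q_n=X(n)\otimes V$ and $r=\lfloor\log_pn\rfloor$. In Sections \ref{sec:coeff} and \ref{sec:Koszul}, all auxiliary choices are made first, and $r$ is then taken sufficiently large. A quantity is \emph{bounded} if it has a bound independent of $n$. In bounded degrees $\pi_*Q$ agrees with $\pi_*(\MU\otimes V)$, so it injects into both $\BP_*Q$ and $\pi_*(\MU\otimes T)$.
\end{cnv}

By change of rings, $\BP_*Q$-modules in $\BP_*\BP$-comodules are the same as comodules over the Hopf algebroid
\[\cO=(\BP_*/J)[x_d],\qquad\Gamma=\cO[t_{r+1},t_{r+2},\dots].\]
We put $\bar\cO=\cO/I_h$. The comodule $\cO$ has a filtration by shifts of $\bar\cO$, of a length $\ell$ that depends only on $J$.

\begin{rec}[{\cite[Section 4.3]{Green}}]\label{rec:etaR}
Modulo $I_h$, the element $\eta_R(v_{h+i})$ lies in the ideal $(v_h,v_{h+1},\dots)$ and involves no $t_j$ with $j>i$. Its terms that are linear in the $v$'s are
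\[v_{h+i}+\sum_{0\le j<i}v_{h+j}\,t_{i-j}^{p^{h+j}}.\]
Since $I_h$ is nilpotent modulo $J$, there is an $N_0$, independent of $i$, with the following property. The element
\[\xi_i=\eta_R(v_{h+i})^{N_0}\]
is a primitive of $\BP_*Q_{p^i}$, and as a polynomial in $t_i$ it has degree $qN_0$ and leading coefficient a power of $v$.
\end{rec}

\begin{rec}\label{rec:syn}
We use $\BP$-synthetic spectra \cite{Pst}; see also \cite[Section 9, Appendix A]{BHS}. From now on $\nu$ denotes the synthetic analog. We index the groups $\pi_{d,s}$ by stem $d$ and filtration $s$, so there are exact sequences
\[\pi_{d,s+N}X\xrightarrow{\tau^N}\pi_{d,s}X\to\pi_{d,s}(X/\tau^N)\to\pi_{d-1,s+N+1}X.\]
Inverting $\tau$ recovers spectra. Reduction modulo $\tau$ takes the $\nu Q$-modules used below to bounded complexes of $\Gamma$-comodules, and takes $\pi_{d,s}$ to $\Ext_\Gamma^{s,d+s}$.

Call a connective $Q$-module $Z$ \emph{admissible} if $\BP_*Z$ is free over $\BP_*Q$. We need two facts.
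\begin{enumerate}
\item If $Z$ is admissible, $s>0$, and $d<sp^r$, then $\pi_{d,s}\nu Z=0$. This follows from $\tau$-completeness and the connectivity of the cobar complex of $\Gamma$.
\item Let $X$ be a homotopy commutative synthetic ring in which $p^{i_0}=0$. If $x\in\pi_{2d,0}(X/\tau)$, then $x^{p^{i_0l}}$ lifts to $X/\tau^{2^l}$. Indeed, the obstruction to lifting from $X/\tau^N$ to $X/\tau^{2N}$ is a derivation, by Burklund's Leibniz rule \cite[Theorem 2.34]{CDN}.
\end{enumerate}
\end{rec}

We will often use the following observation. In a commutative ring with $p^{i_0}=0$, two elements whose difference is nilpotent of bounded order have the same $p^j$th power for some bounded $j$.

\section{Coefficients of the Bockstein}\label{sec:coeff}

\begin{dfn}
A \emph{Bockstein coefficient} is an element of $\pi_*Q[v^{-1}]$ of the form $\langle y,(\rho_k)_*\beta\rangle$, where $y\in Q[v^{-1}]^*(\K_k)$ and $\beta$ lies in the reduced $Q[v^{-1}]$-homology of $\CP^\infty$.
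\end{dfn}

If $A$ has Bockstein exponent at most $c$, then the $c$th power of every Bockstein coefficient vanishes in $\pi_*(Q[v^{-1}]\otimes A)$.

Let $C_a(z,z')=\big((z+z')^{p^{a+1}}-z^{p^{a+1}}-z'^{\,p^{a+1}}\big)/p$, and define
\[\bar b_{i,a}=[C_a(t_i\otimes1,1\otimes t_i)]\in\Ext^2_{\F_p[t_{r+1},t_{r+2},\dots]}(\F_p)\qquad(r<i\le 2r).\]
The \emph{Thom reduction} of a class in $\pi_{*,2}\nu Q$ is its image in this group, obtained by reducing modulo $\tau$ and then along $\cO\to\F_p$. This section is devoted to the following theorem.

\begin{thm}\label{thm:realize}
Fix $w\ge1$, and let $r$ be sufficiently large. For $r<i\le r+w$ and $0\le a<h$, there is a class $b_{i,a}\in\pi_{*,2}\nu Q$ whose Thom reduction is $\pm\bar b_{i,a}$ and whose image in $\pi_*Q[v^{-1}]$ is a Bockstein coefficient.
\end{thm}

We will expand a cohomology class of $\K(\Z,3)$ in powers of an invariant function on a $\CP^\infty$-bundle. The coefficients of this expansion are the $b_{i,a}$. To recognize them as Bockstein coefficients, we first need a finite model of $\rho_k$.

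\subsection{A finite model for the Bockstein}

\begin{lem}\label{lem:sections}
For each $k$ there are a finite connected complex $K'$ over $\K_k$ and a constant $C$ with the following properties. Let $Y$ be the homotopy pullback $\CP^\infty\times_{\K_k}K'$.
\begin{enumerate}
\item There are $T$-linear sections $\sigma\colon T\otimes\K_{k+}\to T\otimes K'_+$ and $s\colon T\otimes\CP^\infty_+\to T\otimes Y_+$. The composite of $s$ with the projection to $K'$ is $\sigma\rho_k$.
\item There are maps $Y_1\to Y_2\to\cdots\to Y$ over $K'$, where $Y_m$ is a bundle of complex projective spaces with $\dim Y_m\le Cm$. On fibers these are the standard inclusions into $\CP^\infty$. The section $s$ lifts to maps $s_m\colon T\otimes\CP^m_+\to T\otimes Y_{m+}$, which are compatible up to homotopy.
\end{enumerate}
\end{lem}

\begin{proof}
The constant local system $T$ on $\K_k$ is the filtered colimit of the local systems $i_!T$, over finite subcomplexes $i\colon K'\to\K_k$. It is compact, so some $i_!T\to T$ has a section. Take colimits over $\K_k$ to get $\sigma$. Pull back to $\CP^\infty$ and take colimits to get $s$. By construction, $s$ restricts to a section over each $\CP^m$.

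The space $Y$ is the principal $\CP^\infty$-bundle classified by the torsion class $K'\to\K_k\to\K(\Z,3)$. By Serre's theorem \cite[Th\'eor\`eme 1.6]{Gro}, this class lifts to some $\mathrm{BPU}(e)$. Thus $Y=K'\times_{\mathrm{BPU}(e)}\mathrm{BU}(e)$ carries a vector bundle $\lambda$, whose restriction to a fiber is a sum of $e$ tautological lines. The sphere bundle $S(j\lambda)$ is equivalent to a $\CP^{ej-1}$-bundle over $K'$.

Let $\alpha\in\pi_0\Gamma(Y;T\otimes S^\lambda)$ be the Euler class. The fiber of $Y\to\CP^\infty$ is a $\mathrm{B}\Z/p^k$-bundle over $K'$, and $\operatorname{colim}_jS^{j\lambda}=0$. By Recollection \ref{rec:ambi}, some power $\alpha^N$ vanishes on this fiber. Since $\CP^m$ is covered by $m+1$ contractible open sets, $\alpha^{N(m+1)}$ vanishes over $\CP^m$. Hence $s$ lifts to $S(N(m+1)\lambda)$ over $\CP^m$. Applying the same vanishing to the difference of two lifts, we see that they agree in $S(2N(m+1)\lambda)$. Take this last space as $Y_m$.
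\end{proof}

Fix $k$ with $q^k\ge p^{w+h}$, together with the data of Lemma \ref{lem:sections}. Fix an integer $\Lambda\ge\max(C,p^{w+h})$, and put $D=\Lambda p^r$.

\subsection{Truncated bar constructions}

\begin{cnstr}
View $\CP^\infty$ as the topological monoid of nonzero complex polynomials up to scalars. It is filtered by degree. Let $\mathsf{B}_d$ and $\mathsf{E}_d$ be the simplicial subspaces of the usual bar constructions with $s$-simplices
\begin{align*}
\mathsf{B}_{d,s}&=\{(g_1,\dots,g_s):\textstyle\sum\deg g_j\le d\},\\
\mathsf{E}_{d,s}&=\{(g_1,\dots,g_s,f):\textstyle\sum\deg g_j\le d,\ \deg f+\sum\deg g_j\le D\}.
\end{align*}
These are finite complexes with even cells, and all simplices with $s>d$ are degenerate. The spaces $|\mathsf{B}_d|$ exhaust $\K(\Z,3)$. The total space of the universal $\CP^\infty$-bundle over $|\mathsf{B}_d|$ is obtained from $|\mathsf{E}_d|$ by attaching cells of dimension greater than $2D$.

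Define a homotopy commutative synthetic ring
\[\cE_d=\operatorname{Tot}\,\nu\big(Q^{\mathsf{E}_{d,\bullet}}\big).\]
Its underlying spectrum is $Q^{|\mathsf{E}_d|}$. Modulo $\tau$, it is the complex $C_d^\bullet$ with
\[C_d^s=\cO[z_1,\dots,z_s,x]/(z\text{-degree}>d,\ \text{total degree}>D).\]
This is a truncation of the cochain complex of the formal group acting on its own functions by translation.
\end{cnstr}

The $\nu Q$-module $\cE_d$ has cells in stems at least $-2D-d$ and filtrations at most $d$. By Recollection \ref{rec:syn}(1), its homotopy in nonpositive stems vanishes above a bounded filtration.

\begin{lem}\label{lem:u}
For each $d$ there is a bounded power $P$ of $p$ such that $x^P$ lifts to a class $u\in\pi_{-2P,0}\cE_d$. Any two lifts have the same $p^j$th power for some bounded $j$.
\end{lem}

\begin{proof}
Translation changes $x$ by a multiple of $z$, and $z^{d+1}=0$. The $\Gamma$-coaction changes $x$ by a multiple of $x^{p^{r+1}}$, whose $\Lambda$th power vanishes. So a bounded $p$-power of $x$ is invariant under both, and defines a class in $\pi_{*,0}(\cE_d/\tau)$. A further bounded power lifts to $\cE_d$, by Recollection \ref{rec:syn}(2) and the bound on filtrations. Two lifts differ by a multiple of $\tau$, which is nilpotent of bounded order by the same bound.
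\end{proof}

Choose $d_0\ge\Lambda$ so that $K'\to\K(\Z,3)$ lands in $|\mathsf{B}_{d_0}|$, and put $m=p^r$. Since $\dim Y_m<2D$, we obtain a map $Y_m\to|\mathsf{E}_{d_0}|$ over $|\mathsf{B}_{d_0}|$, along which we pull back classes. Write
\[Q[v^{-1}]^*(\CP^m)=Q[v^{-1}]^*[t]/t^{m+1}.\]

\begin{lem}\label{lem:unit}
For $d=d_0$, we may choose $P$ and $u$ so that $s_m^*u$ is a unit multiple of $t^{P'}$, where $P'=P/q^k$.
\end{lem}

\begin{proof}
We first work over $\MU\otimes T$. The map from the fiber of $Y\to K'$ to $\CP^\infty$ is $[p^k]$. Modulo $I_h$ we have $[p^k](x)=g(x^{q^k})$, with $g$ invertible under composition. So there is a power series $\epsilon(t)$, equal to a unit times $t$, which restricts to $x^{q^k}$ modulo $I_h$ on the fiber.

Assume that $q^k$ divides $P$. The class $u-\epsilon(t)^{P'}\in(\MU\otimes T)^*(Y_m)$ is nilpotent of bounded order on the fiber. As $K'$ is a fixed finite complex, it is nilpotent of bounded order on $Y_m$. After replacing $u$ by a bounded $p$-power, we have $u=\epsilon(t)^{P'}$. Then $s_m^*u=\epsilon(t)^{P'}$ over $\MU\otimes T$.

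Now work over $Q[v^{-1}]$. The coefficients of $1,t,\dots,t^{P'}$ in $s_m^*u$ can be computed using $s_{P'}$, which is a fixed map between finite $T$-modules. After multiplication by a bounded power of $v$, they therefore come from bounded degrees of $\pi_*Q$. So they are determined by their images in $\pi_*(\MU\otimes T)$. The last of them is a unit, and the others vanish.
\end{proof}

We fix such $P$ and $u$, with $P>d_0$.

\begin{cnstr}
Let $\iota$ be the fundamental class of $\K(\Z,3)$. The class $\mathcal{P}^{p^a}\cdots\mathcal{P}^p\mathcal{P}^1\iota$ restricts on $\Sigma\CP^\infty$ to the suspension of $z^{p^{a+1}}$. Here $\mathcal{P}^j=\mathrm{Sq}^{2j}$ if $p=2$. Its Bockstein is therefore represented in bar filtration $2$ by $\pm C_a(z_1,z_2)$. Up to sign this Bockstein is the value of a Milnor primitive on $\iota$, and Tamanoi \cite{Tam} proved that it lifts to $\BP^*\K(\Z,3)$.

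Such a lift has bar filtration at least $2$, by parity. In bounded stems $\nu Q$ agrees with $\nu(\MU\otimes V)$. So for any fixed $d$ we obtain a class
\[y_a\in\pi_{*,2}\operatorname{Tot}\,\nu\big(Q^{\mathsf{B}_{d,\bullet}}\big)\]
with Thom reduction $\pm C_a(z_1,z_2)$. We use the same name for its image in $\cE_d$.
\end{cnstr}

\begin{lem}\label{lem:expand}
There are classes $b_j\in\pi_{*,2}\nu Q$ such that $y_a=\sum_{Pj\le D}b_ju^j$ in $\pi_{*,2}\cE_{d_0}$.
\end{lem}

\begin{proof}
Start with $P_0=P$ and $u_0=u$, and put $d_l=(d_{l-1}+1)P_{l-1}$. By Lemma \ref{lem:u}, we may choose $P_l>d_l$ and a lift $u_l$ of $x^{P_l}$ to $\cE_{d_l}$ that restricts to a power of $u_{l-1}$. Let $\cZ_l$ be the cofiber of the map
\[\bigoplus_{P_lj\le D}\nu Q\cdot u_l^j\longrightarrow\cE_{d_l}.\]
Restriction gives maps $\cZ_l\to\cZ_{l-1}$, and $\cZ_l/\tau$ is the complex $C_{d_l}^\bullet/\cO[x^{P_l}]$.

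We claim that these maps are zero on cohomology after tensoring with $\bar\cO$. In characteristic $p$, the equation $z^{P_{l-1}}=0$ defines a subgroup $H$ of the formal group. Let $C_H^\bullet$ be its cochain complex with coefficients in $\bar\cO[x]$, truncated above total degree $D$. Its cohomology is the truncation of $\bar\cO[x^{P_{l-1}}]$, in degree $0$. To see this, filter by total degree, which reduces the assertion to faithfully flat descent along an iterated Frobenius of $\Ga$. By the choice of $d_l$, the restriction $C_{d_l}^s/I_h\to C_{d_{l-1}}^s/I_h$ factors through $C_H^s$ for $s\le d_{l-1}+1$. The target has no cohomology above degree $d_{l-1}$, so the claim follows.

The complexes $\cZ_l/\tau$ are degreewise free over $\cO$. Hence any composite of $\ell$ restriction maps is zero on their cohomology. They lie in nonnegative degrees, so a composite of $\ell(s+1)$ restriction maps is zero on $\Ext_\Gamma^s$. Such a composite takes each class of filtration $s$ to a multiple of $\tau$.

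In nonpositive stems, the homotopy of $\cZ_0$ vanishes above a bounded filtration $s_1$. Take $L=\ell(s_1+1)^2$. Then $\pi_{*,2}\cZ_L\to\pi_{*,2}\cZ_0$ is zero in these stems. Since $y_a$ is defined on $\cE_{d_L}$, it maps to zero in $\cZ_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:realize}]
Let $j_0=p^{i+a+1}/P$, and define $b_{i,a}$ to be the coefficient $b_{j_0}$ of Lemma \ref{lem:expand}.

On $Y_m$, the class $y_a$ is pulled back from $K'$. By Lemma \ref{lem:sections},
\[\rho_k^*\sigma^*y_a=\sum_jb_j\,(s_m^*u)^j\qquad\text{in }Q[v^{-1}]^*(\CP^m).\]
By Lemma \ref{lem:unit}, the powers $(s_m^*u)^j$ with $P'j\le m$ are part of a basis, and the other powers vanish. Our choice of $k$ gives $0<P'j_0\le m$. Pairing with the dual basis element shows that $b_{j_0}$ is a Bockstein coefficient.

It remains to compute the Thom reduction. After base change to $\F_p$, the formal group is additive. The Hopf algebra $\F_p[t_{r+1},\dots]$ represents the group of series
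\[\gamma(x)=x+\theta_\gamma(x),\qquad\theta_\gamma(x)=\sum_{j>r}t_j(\gamma)x^{p^j}.\]
Modulo $x^{D+1}$, composition is addition of the $\theta$'s, so conventions about inverses affect only signs. Use homogeneous coordinates $x_0,\dots,x_s$ on $C_{d_0}^s$, with $z_j=x_{j-1}-x_j$ and $x=x_s$. The $\Ext$ groups of $C^\bullet_{d_0}\otimes_{\cO}\F_p$ are computed by the diagonal of the double complex, whose $s$-cochains are functions of $(\gamma_1,\dots,\gamma_s;x_0,\dots,x_s)$. Substitute
\[x_j=\gamma_1\cdots\gamma_j(X),\]
where $X$ is a new variable with $X^{D+1}=0$. This respects the truncations, since $d_0\ge\Lambda$. It defines a cosimplicial map to the cobar complex with trivial coefficients $\F_p[X]/X^{D+1}$.

The substitution takes $x^P$ to $X^P$, and takes $y_a$ to $\pm C_a(\theta_{\gamma_1}(X),\theta_{\gamma_2}(X))$. The class of a symmetric cocycle pulls back additively along sums of homomorphisms. So the latter class is $\pm\sum_j\bar b_{j,a}X^{p^{j+a+1}}$. Now compare coefficients of $X^{p^{i+a+1}}$.
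\end{proof}

\section{Koszul complexes}\label{sec:Koszul}

\begin{cnv}
For the rest of the paper, $A$ is an $\E_1$-ring of Bockstein exponent at most $c$.
\end{cnv}

\begin{cnstr}\label{cnstr:Kos}
Fix $w$, and let $r$ be sufficiently large. Let $\sKos$ be the tensor product over $\nu Q$ of the cofibers $\nu Q/b_{i,a}^c$, for $r<i\le r+w$ and $0\le a<h$. Let $\Kos$ be its underlying $Q$-module. There are unital module maps
\[\Kos\to Q[v^{-1}]\otimes A\qquad\text{and}\qquad\sKos\to\nu(\BP\otimes Q).\]
Indeed, each target is an algebra in which the $b_{i,a}^c$ vanish, so we may map in each cofiber and multiply. In bounded degrees, $\pi_*\Kos=\pi_*Q$.
\end{cnstr}

In stems up to $p^{r+w}$, Recollection \ref{rec:syn}(1) allows filtrations as large as $p^w$. Killing the $b_{i,a}^c$ makes the bound linear in $w$.

\begin{prop}\label{prop:window}
Fix $w$, and let $r$ be sufficiently large. If $Z$ is an admissible $Q$-module, then a bounded power of $v$ annihilates
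\[\pi_{d,s}\big(\nu Z\otimes_{\nu Q}\sKos\big)\qquad\text{for all }d\le p^{r+w}\text{ and }s>2chw.\]
\end{prop}

\begin{proof}
We first show that a bounded power of $v_h$ annihilates
\begin{equation}\label{eq:alg}
\Ext_\Gamma^{s,t}\big(\bar\cO\otimes_\cO\sKos/\tau\big)\qquad\text{for }t\le2p^{r+w}\text{ and }s>2chw.
\end{equation}
Let $\kappa\subset\bar\cO$ be generated by the $x_d$ and by $v_h,\dots,v_{h+r}$. These elements are invariant, by Recollection \ref{rec:etaR}. Give $\kappa$ weight $0$. For $i>r$, give $t_i$ weight $|t_i|$, and give $v_{h+i}$ weight $q|t_i|=|v_{h+i}|-|v_h|$. This defines an increasing filtration of $(\bar\cO,\Gamma/I_h)$, in which the weight of a monomial is at most its degree.

In weights at most $2p^{r+w}$, only the indices $r<i\le r+w$ occur. For these, in the associated graded,
\[t_i\text{ is primitive},\qquad\eta_R(v_{h+i})=v_{h+i}+v_ht_i^q.\]
Place each $b_{i,a}$ in weight equal to its internal degree. Its leading term is then its Thom reduction $\pm\bar b_{i,a}$. Forming the Koszul complex in filtered comodules, we obtain a filtered complex that computes \eqref{eq:alg}. In our range, its associated graded is
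\[\kappa\otimes\bigotimes_{i=r+1}^{r+w}C^*\Big(\Ga;\ \F_p[v_h][v_{h+i}]\big/(\bar b_{i,0}^{\,c},\dots,\bar b_{i,h-1}^{\,c})\Big),\]
where tensor products are over $\F_p[v_h]$ and the quotients are derived.

Grade the $i$th factor by weight divided by $|t_i|$. Only gradings up to $2p^w$ are relevant. So boundedly many weights occur, and each contributes the base change to $\kappa$ of perfect $\F_p[v_h]$-complexes taken from a finite list independent of $n$. It is thus enough to check vanishing after inverting $v_h$.

After inverting $v_h$, the affine line with coordinate $v_{h+i}$ is $\Ga/\alpha_q$. The ring $\mathrm{H}^*(\alpha_q)$ is free over $\F_p[\bar b_{i,0},\dots,\bar b_{i,h-1}]$ on classes of degree at most $h$. So each factor has cohomology in degrees at most $(2c-1)h$. This proves the assertion about \eqref{eq:alg}.

Now filter the comodule associated to $Z$ by the spans of its basis elements of degree less than $jp^r$. Since $p^r<|t_{r+1}|$, each layer is a sum of nonnegative shifts of $\cO$, and boundedly many layers are relevant. Hence a bounded power of $v$ annihilates the homotopy of $(\nu Z\otimes_{\nu Q}\sKos)/\tau$ in the range \eqref{eq:alg}.

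A class as in the statement therefore becomes divisible by $\tau$ after multiplication by a bounded power of $v$. Repeat this. By Recollection \ref{rec:syn}(1), the groups in stems at most $2p^{r+w}$ vanish above filtration $2chw+2p^w$. So we reach zero after boundedly many steps, and for large $r$ we stay in the range \eqref{eq:alg} throughout.
\end{proof}

Proposition \ref{prop:window} concerns a finite range of stems, whereas each $X(n)$ is an infinite complex. The next result lets us replace $X(n)$ by a skeleton of dimension proportional to $n$.

\begin{prop}\label{prop:compress}
There are constants $C_1$ and $r_1$, depending only on $p$, $h$, $V$, $v$, and $c$, such that for all $r\ge r_0\ge r_1$ there is a unital map
\[X(p^r)\longrightarrow X(p^{r_0})\otimes\MU^{(C_1p^r)}\otimes T\otimes A.\]
\end{prop}

\begin{proof}
It suffices to construct, for large $r$, a unital map
\[X(p^{r+1})\to X(p^r)\otimes\MU^{(C_1p^r)}\otimes T\otimes A.\]
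Such maps may be composed, using the products on $\MU$ and $T\otimes A$, and the dimensions of the skeleta form a geometric series.

Take $n=p^{r+1}-1$, so that $Q'=Q_{n+1}$ is an admissible $Q$-module. By Recollection \ref{rec:syn}(2), the primitive $\xi=\xi_{r+1}^{p^{i_0l}}$ lifts to $\nu Q'/\tau^{2^l}$. Its degree is at most $p^{r+w}$, where $w=w_0+i_0l$ and $w_0$ is independent of $l$ and $r$. Fix $l$ with $2^l\ge2chw$. The obstruction to lifting further to $\nu Q'$ has filtration $2^l+1$. By Proposition \ref{prop:window}, there is a bounded $a$ such that $v^a\xi$ lifts to a class $\zeta$ in $\nu Q'\otimes_{\nu Q}\sKos$.

Let $F_j\subset X(n+1)$ be the $X(n)$-submodule formed by the cells of dimension at most $2nj$. Let $E=qN_0p^{i_0l}$ be the degree of $\xi$ in $t_{r+1}$. Then $|\zeta|=2nE+\varepsilon$, with $\varepsilon$ bounded. Multiplication by $\zeta$ is a map of $Q$-modules
\[\Sigma^{|\zeta|}Q'\longrightarrow Q'\otimes_Q\Kos.\]
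By cellular approximation, it raises the filtration by $E$. On each graded piece it is an element of $\pi_\varepsilon\Kos=\pi_\varepsilon Q$. Mapping to $\BP\otimes Q$, we see that this element is the leading coefficient of $v^a\xi$, which is a power of $v$.

Compose with $\Kos\to Q[v^{-1}]\otimes A$ and extend linearly. We obtain a self-map of $X(n+1)\otimes T\otimes A$ that raises the filtration by $E$ and is an equivalence on graded pieces. Its cofiber is $F_{E-1}\otimes T\otimes A$. This gives a unital map
\[X(n+1)\to F_{E-1}\otimes T\otimes A.\]

Finally, $X(n)\otimes\MU$ has even homotopy, so it receives a unital $X(n)$-module map from $F_{E-1}$. By cellular approximation this factors through $X(n)\otimes\MU^{(2nE)}$. Compose with a unital map $X(n)\to X(p^r)$, and take $C_1=2pE$.
\end{proof}

\section{Raising Adams filtration}\label{sec:gap}

The ring $A$ plays no role in this section. Put $n_1=p^{2h-1}$. A homotopy class of a spectrum $Z$ has \emph{$X(n)$-filtration at least $s$} if it lifts to $\cI(X(n))^{\otimes s}\otimes Z$.

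\begin{prop}\label{prop:gap}
For each $s>h^2$ there is an integer $g$ such that the following holds for all large $r$. Let $Z=Z'\otimes X(n_1)\otimes T$, where $Z'$ is any spectrum. Then every class in $\pi_*Z$ of $X(p^r)$-filtration at least $s$ has $X(p^{r+g})$-filtration at least $s+1$.
\end{prop}

The point is that $g$ does not depend on $r$. We begin with the corresponding fact about groups. Let $G$ be the automorphism group of the height $h$ Honda formal group over $\overline{\F}_p$, and let $G_j$ be the subgroup of elements congruent to $1$ modulo $p^j$. For $j\ge2$ this is a uniform pro-$p$ group of dimension $h^2$. By Lazard \cite{Laz65}, it has cohomological dimension $h^2$, and $\mathrm{H}^*(G_j;\F_p)$ is exterior on $\mathrm{H}^1$.

\begin{lem}\label{lem:inflation}
Let $s>h^2$ and $j\ge s+3$. For every $\F_p[G_2/G_j]$-module $F$, the inflation map $\mathrm{H}^s(G_2/G_j;F)\to\mathrm{H}^s(G_2/G_{j+s+3};F)$ is zero.
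\end{lem}

\begin{proof}
For $2\le i\le j$ we have $G_j/G_{j+i}\cong(\Z/p^i)^{h^2}$. The mod $p$ cohomology of this group surjects onto that of $G_j$. The kernel is generated by the polynomial classes in degree $2$. For $i<j$, these classes inflate to zero on $G_j/G_{j+i+1}$.

Let $N_i$ be the fiber of $R\Gamma(G_j/G_{j+i};\F_p)\to R\Gamma(G_j;\F_p)$, as a complex of $G_2/G_j$-modules. It has cohomology in nonnegative degrees, and $N_i\to N_{i+1}$ is zero on cohomology for $2\le i<j$. A class in $\mathrm{H}^s(G_2/G_{j+2};F)$ dies in $\mathrm{H}^s(G_2;F)=0$, so it comes from $\mathrm{H}^s(G_2/G_j;N_2\otimes F)$. After $s+1$ transition maps it is zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gap}]
We show that the map between the $E_2^s$-terms of the two Adams spectral sequences is zero.

Let $\cM_n$ be the moduli stack of formal group laws modulo degree $n+1$. The ring $\pi_*X(n)$ carries such a truncated law, and $X(n)_*X(n)$ represents its strict coordinate changes. Thus the even and odd parts of $X(n)_*Z$ are quasicoherent sheaves $\cF$ on $\cM_n$, whose cohomology is the $E_2$-term. For $n'\ge n$, the map of $E_2$-terms factors through the pullback
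\[\mathrm{H}^s(\cM_n;\cF)\to\mathrm{H}^s(\cM_{n'};\cF)\]
along the flat map $\cM_{n'}\to\cM_n$.

For large $n$, the sheaf $\cF$ is annihilated by a fixed power of $I_h$, and $v_h$ acts invertibly on it. Moreover, the factor $X(n_1)$ makes $\cF$ a module over the algebra of functions on the space of strict coordinates modulo degree $n_1+1$. These properties pass to pullbacks and to the layers of the $I_h$-adic filtration. At the cost of multiplying $g$ by a constant, we may assume that $I_h\cF=0$. We may also extend scalars to $\overline{\F}_p$.

Coordinate changes act transitively on the smooth scheme of truncated laws of height exactly $h$ \cite{Laz55}. So the height $h$ locus of $\cM_n$ is $\mathrm{B}H_n$, where $H_n$ is the automorphism group scheme of the truncated Honda law. The sheaf $\cF$ corresponds to a representation $F$ of $H_n$.

An element $f=\sum f_ix^i$ of $H_{qn}$ commutes with $[p](x)=x^q$, so $f_i^q=f_i$ for $i\le n$. Hence the image of $H_{qn}$ in $H_n$ is \'etale. It equals the image of $G$, as one sees by formally subtracting endomorphisms $ax^{p^i}$, with $a\in\F_q$, one leading term at a time. The kernel of $G\to H_{p^r}$ consists of the automorphisms that agree with $x$ below degree $p^{r+1}$. It is $G_j$ when $r=hj-1$.

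Put $j=\lceil(r+1)/h\rceil$ and $g=h(s+5)$. We have shown that $H_{p^{r+g}}\to H_{p^r}$ factors as
\[H_{p^{r+g}}\to G/G_{j+s+3}\to G/G_j\to H_{p^r}.\]
A Sylow $p$-subgroup of $G/G_2$ acts freely on the space of strict coordinates modulo degree $n_1+1$. Equivariant modules over the functions on that space therefore have no higher $G/G_2$-cohomology. By the Hochschild--Serre spectral sequence, $\mathrm{H}^s(G/G_i;F)$ injects into $\mathrm{H}^s(G_2/G_i;F)$ for $i\ge j$. Now apply Lemma \ref{lem:inflation}.
\end{proof}

\section{Comparing rates of growth}\label{sec:growth}

\begin{thm}\label{thm:Xn}
For $r_0$ sufficiently large, $X(p^{r_0})\otimes T\otimes A$ is $L_h$-local.
\end{thm}

\begin{proof}
Write $A'=X(p^{r_0})\otimes T\otimes A$. For spectra $\cI$ and $\cI'$ over $\Sbb$, write $\cI\preceq\cI'$ if the map $\cI\to A'$ factors through $\cI'\otimes A'$. This relation is transitive and is compatible with tensor products. We have $\cI\preceq\cI(Z)$ exactly when $\cI\to Z\otimes A'$ is null. In particular, a unital map $Z\to Z'\otimes A'$ gives $\cI(Z)\preceq\cI(Z')$.

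Abbreviate $\cI_r=\cI(X(p^r))$ and $\cI'_r=\cI(\MU^{(C_1p^r)})$. Take $r_0\ge r_1$. By Proposition \ref{prop:compress} and the connectivity of $X(n)\to\MU$, there is a constant $g_1$ with
\begin{equation}\label{eq:interleave}
\cI_r\preceq\cI'_r\preceq\cI_{r+g_1}\qquad(r\ge r_0).
\end{equation}
The second factorization already exists over $\Sbb$.

Put $s=h^2+1$. Since $\cI'_r$ is finite, the map $(\cI'_r)^{\otimes s}\to X(n_1)\otimes T$ may be viewed as a homotopy class of $X(p^{r+g_1})$-filtration at least $s$. Apply Proposition \ref{prop:gap} a total of $s$ times. We obtain a constant $g_2$, independent of the large integer $r_0$, such that
\begin{equation}\label{eq:double}
\cI_r^{\otimes s}\preceq\cI_{r+g_2}^{\otimes2s}\qquad(r\ge r_0).
\end{equation}

Now choose $m$ so large that $e=4chm+1$ satisfies
\[eC_1\le p^m\qquad\text{and}\qquad e^{g_2}<2^m.\]
Put $w=2m$, and take $r_0$ large enough for Proposition \ref{prop:window}. The complex $(\cI'_{r+m})^{\otimes e}$ has free homology and dimension at most $eC_1p^{r+m}\le p^{r+w}$. Its map to $\Sbb$ is a product of $e$ maps of Adams--Novikov filtration at least $1$. After dualizing, this map is represented by a class in $\pi_{d,e}\nu Z$, where $Z$ is an admissible $Q_{p^r}$-module and $d\le p^{r+w}$. Since $e>2chw$, it dies in $\Kos[v^{-1}]$, and hence in $X(p^r)\otimes T\otimes A$. That is,
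\begin{equation}\label{eq:slow}
\cI_{r+m}^{\otimes e}\preceq\cI_r\qquad(r\ge r_0).
\end{equation}

We have $\cI_{r_0}\preceq0$, so \eqref{eq:slow} gives $\cI_{r_0+lm}^{\otimes e^l}\preceq0$ for all $l$. On the other hand, \eqref{eq:double} gives
\[\cI_r^{\otimes s}\preceq\cI_{r+jg_2}^{\otimes2^js}\]
for all $j$. Take $l=\lceil(r-r_0+jg_2)/m\rceil$. Since $e^{g_2}<2^m$, we have $e^l\le2^j$ for large $j$. Therefore $\cI_r^{\otimes s}\preceq0$ for every $r\ge r_0$.

By \eqref{eq:interleave}, the map $(\cI'_r)^{\otimes s}\otimes A'\to A'$ is null for every $r\ge r_0$. Passing to the colimit, we find that
\[\cI(\MU)^{\otimes s}\otimes A'\otimes\mathsf{C}\longrightarrow A'\otimes\mathsf{C}\]
is zero on homotopy groups. It is also an equivalence, because $\MU\otimes T\otimes\mathsf{C}=0$. So $A'\otimes\mathsf{C}=0$.
\end{proof}

\section{Descent to the sphere}\label{sec:descent}

Since $X(1)=\Sbb$, Theorem \ref{thm:ring} follows from Theorem \ref{thm:Xn} and the next proposition, by downward induction.

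\begin{prop}\label{prop:descent}
If $X(n+1)\otimes T\otimes A$ is $L_h$-local, then so is $X(n)\otimes T\otimes A$.
\end{prop}

As in Proposition \ref{prop:compress}, we cut $X(n+1)$ down by a self-map. This time we do not control the filtration of the self-map. We compensate with a quantitative form of the nilpotence theorem, due to Hopkins and Smith.

\begin{rec}[{\cite[Proposition 3.28, Theorem 3.30]{Mat}}]\label{rec:curve}
There is a function $\varphi(d)=o(d)$ such that, for every $(-d)$-connective spectrum $Z$, each element of $\pi_0Z$ of Adams--Novikov filtration at least $\varphi(d)$ is zero.
\end{rec}

\begin{proof}[Proof of Proposition \ref{prop:descent}]
If $n+1$ is not a power of $p$, then $X(n)$ is a retract of $X(n)\otimes X(n+1)$, by Recollection \ref{rec:Xn}. So suppose that $n+1=p^i$, and put $Q=Q_n$.

\emph{A monic self-map.} The Adams--Novikov spectral sequence of $L_hQ_{n+1}$ converges, and has a horizontal vanishing line at a finite page. By the Leibniz rule, some power
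\[\xi=v^at_i^E+(\text{lower powers of }t_i)\]
of $\xi_i$ is a Hurewicz image. By hypothesis, $\xi$ is then the Hurewicz image of a class in $\pi_*(Q_{n+1}[v^{-1}]\otimes A)$.

Let $\chi\in\pi_{2n-1}Q$ be the attaching map of the cell $t_i$. Let $Q''$ be the free $\E_1$-algebra in $Q$-modules on the unital module $Q/v^a\chi$. It has one cell in each dimension $j(2n+a|v|)$, and $\BP_*Q''=(\BP_*Q)[t']$. There is an algebra map $Q''\to Q_{n+1}$ with $t'\mapsto v^at_i$. For $a=0$ this map would be a homology isomorphism, so in general it is an equivalence after inverting $v$. Moreover, $v^{a(E-1)}\xi=f(t')$ for a monic polynomial $f$ of degree $E$ over $\BP_*Q$.

Put $A_0=\tau_{\ge0}A$ and $R=A_0\otimes Q$. Since $T\otimes A_0\simeq T\otimes A$, we have $R[v^{-1}]\simeq X(n)\otimes T\otimes A$. For some $b$, there is a class $\zeta\in\pi_*(A_0\otimes Q'')$ with Hurewicz image $v^bf(t')$.

Let $F_j$ be the cell filtration of the $R$-module $A_0\otimes Q''$. By cellular approximation, right multiplication by $\zeta$ raises filtration by at most some $E'\ge E$. For $j\ge E'$, define
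\[U_j=\operatorname{cofiber}\big(\zeta\colon\Sigma^{|\zeta|}F_{j-E'}\to F_j\big).\]
The colimit of the $U_j[v^{-1}]$ is the cofiber of a self-map of $X(n+1)\otimes T\otimes A$, so it is $L_h$-local.

\emph{A uniform vanishing statement.} We claim that there is an $m$ such that
\begin{equation}\label{eq:null}
(U_{j+2m}/U_j)[v^{-1}]\longrightarrow(U_{j+3m}/U_{j+m})[v^{-1}]
\end{equation}
is null for every $j\ge E'$.

Reading cells from the top down identifies $\BP_*(F_{j+l}/F_j)$ with $(\BP_*R)[y]/y^l$. The map that increases $j$ by one is multiplication by $y$. The map $\zeta$ is multiplication by the central element $v^by^{E'}f(1/y)$, which is $v^by^{E'-E}$ times a unit. Thus $v^by^{E'}$ kills its kernel and its cokernel. Write
\[\theta\colon\Sigma^{b|v|}U_{j+l}/U_j\to U_{j+E'+l}/U_{j+E'}\]
for $v^b$ times the transition map. Then $\theta^2$ is zero in $\BP$-homology. After smashing with $\BP$, the source is a cofiber of free $\BP\otimes R$-modules. It follows that $\BP\otimes\theta^4$ is a null map of modules.

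Take $m=4eE'$ and $l=2m$. Then $\theta^{4e}$ has Adams--Novikov filtration at least $e$ in the spectrum of $R$-module maps from its source to its target. Counting cell dimensions, that spectrum is $(-Ce)$-connective for a constant $C$ independent of $e$ and $j$. For large $e$, Recollection \ref{rec:curve} gives $\theta^{4e}=0$. This proves \eqref{eq:null}.

\emph{Conclusion.} Let $Y$ be any spectrum, and put $U'_j=Y\otimes\mathsf{C}\otimes U_j[v^{-1}]$. The colimit of the $U'_j$ is zero. Suppose that a class in $\pi_*U'_j$ dies in $U'_{j+2m}$. It is then the boundary of a class in $U'_{j+2m}/U'_j$, so by \eqref{eq:null} it already dies in $U'_{j+m}$. By descending induction, every class in $\pi_*U'_{E'}$ dies in $U'_{E'+2m}$. Hence the unit
\[R[v^{-1}]\longrightarrow U=U_{E'+2m}[v^{-1}]\]
is zero on homotopy after smashing with $Y\otimes\mathsf{C}$.

Since $f$ is monic of positive degree, $\BP_*U$ is free over $\BP_*R[v^{-1}]$, with the unit as a basis element. So there is a unital module map $U\to\BP\otimes R[v^{-1}]$. As $U$ is finite, this factors unitally through $Z\otimes R[v^{-1}]$, for some finite skeleton $Z$ of $\BP$. Consequently
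\[\cI(Z)\otimes Y\otimes\mathsf{C}\otimes R[v^{-1}]\longrightarrow Y\otimes\mathsf{C}\otimes R[v^{-1}]\]
is surjective on homotopy for every $Y$. Taking $Y$ to be successive powers of $\cI(Z)$, we see that each class in $\pi_*(\mathsf{C}\otimes R[v^{-1}])$ lifts through every power of $\cI(Z)\to\Sbb$. This map is smash nilpotent \cite{DHS,HS}. Therefore $\mathsf{C}\otimes R[v^{-1}]=0$.
\end{proof}

This completes the proof of Theorem \ref{thm:ring}, and with it the proofs of Theorems \ref{thm:main} and \ref{thm:tower}.

\end{document}
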